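\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Localization for kicked rotors]{Dynamical Localization for Quantum Kicked Rotors in Any Dimension: A Nash-Moser Type Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum kicked rotor on $\T^d$, $d\geq1$, has pure point quasi-energy spectrum and Sobolev norms that stay bounded for all time. The kick is assumed small in a fixed norm of finite regularity, and its period lies outside a set of small measure. The kinetic energy is the Laplacian and no auxiliary parameter is needed. As applications, we obtain localization at weak kicks for the original rotor, for any finite number of interacting rotors, and for the quasi-periodically modulated rotor.
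\end{abstract}

\maketitle

\section{Introduction}

A periodically kicked classical rotor can absorb energy without bound. Casati, Chirikov, Izrailev and Ford \cite{CCIF79} found numerically that the energy of its quantum counterpart saturates. This effect, called \textit{dynamical localization}, was linked to Anderson localization in \cite{FGP82} and later observed with cold atoms \cite{Moo95}. Its fate in the presence of several degrees of freedom has been studied for coupled rotors \cite{DF88,Not18} and for a rotor whose kicks are modulated quasi-periodically in time \cite{CGS89,Cha08}. With three or more degrees of freedom, these works indicate a transition between localization at weak kicks and diffusion at strong kicks. The basic model is
\begin{align}\label{rotor}
\ii\partial_\mathsf{t}\Psi=-\Delta\Psi+V(x)\sum_{j\in\Z}\delta(\mathsf t-jT)\Psi,\qquad x\in\T^d=(\R/2\pi\Z)^d,
\end{align}
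whose evolution over one period is
\begin{align}\label{floq}
U=e^{\ii T\Delta}e^{-\ii V}.
\end{align}
The mathematical problem is to show that, for typical $T$, the operator $U$ has pure point spectrum and $\sup_j\|U^j\psi\|_{H^1}<\infty$. Some periods have to be removed. The energy grows quadratically at the quantum resonances \cite{IS80}, and continuous spectrum also occurs at certain Liouville periods \cite{CG84}. Since the Fourier coefficients of the drive do not decay in the time variable, reducibility theorems for smooth drives, such as \cite{EK09}, do not apply.

Most rigorous results concern the \textit{linear} rotor, in which $-\Delta$ is replaced by a first order operator. It leads to an almost-periodic lattice operator. That operator was treated for analytic kicks in \cite{BLS83,FP84}, and for finitely smooth kicks by Shi \cite{Shi23} and Shi-Wen \cite{SW23}. For a quadratic kinetic energy, the fundamental result is due to Bourgain \cite{Bou02}. He proved localization, with exponentially decaying eigenfunctions, for $d=1$, a small cosine kick and kinetic phases $an^2+bn$, provided the \textit{pair} $(a,b)$ avoids a set of small measure. To our knowledge, three cases have remained open even for arbitrarily weak kicks:
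\begin{itemize}
\item several degrees of freedom, that is, $d\geq2$ or modulated kicks;
\item the original model \eqref{rotor}, in which $b=0$ and $T$ is the only parameter;
\item kicks of finite smoothness, studied numerically in \cite{GW05}.
\end{itemize}
In this paper we settle all three at weak coupling.

Our multi-scale argument shares its tame and smoothing estimates with the Nash-Moser mechanism of \cite{Shi23} for matrices with power-law off-diagonal decay. There, each step loses a fixed power of the scale to small divisors. One therefore lets a high norm grow, and recovers smallness in a low norm from the smoothing inequality. The tame inequality keeps the high norm linear in long products. In \cite{Shi23} this is used to diagonalize the operator, under the hypothesis that diagonal entries at distance $|k|$ differ by at least $\gamma|k|^{-\tau}$. That hypothesis fails for \eqref{floq}, because the differences $T(n+k)^2-Tn^2$, $n\in\Z$, are dense modulo $2\pi$ when $T/\pi$ is irrational. We apply these estimates to a different object. At the $k$-th step we construct a nonnegative matrix $F_k$ such that all generalized eigenfunctions $u$ with a given quasi-energy satisfy
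\begin{align}\label{scheme}
|u(x)|\leq\sum_{y\in\mathcal R_k}F_k(x,y)|u(y)|,\qquad \|F_k\|_0\leq2,\qquad \|F_k\|_s\leq C L_k^{2s}.
\end{align}
Here $\mathcal R_k$ is the set of sites that are resonant at the scale $L_k$.

To pass from $k$ to $k+1$ we need, around every site and for every quasi-energy, an annulus that does not meet $\mathcal R_k$. Such annuli were introduced by Bourgain \cite{Bou07} for quasi-periodic operators on $\Z^d$, building on the semi-algebraic method of \cite{BG00}. Here they must be produced with polynomial thresholds and from the single parameter $T$. This is the main new point of the paper. A resonance is a hypersurface in the space of the period and the phases. Its normal at a very distant site points almost in the direction of $T$. A Sard type estimate, in the spirit of \cite{Yom83}, then shows that for most $T$, resonances at widely separated distances have linearly independent normals. So there can be only boundedly many of them. Sobolev norms were used in multi-scale analysis in \cite{BB13,Shi21}, and our final passage to dynamical bounds follows the pattern of \cite{vDK89,GK01}.

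The result is perturbative and says nothing about strong kicks. The excluded set has small, not zero, measure. The required smoothness is far from optimal. For analytic kicks we show that the eigenfunctions are $C^\infty$, but we do not prove exponential decay.

\subsection{Structure of paper}
The main theorem and its applications are in \S2. The tame and smoothing inequalities, the Cayley transform and the semi-algebraic facts we need are recalled in \S3. All parameter exclusions are made in \S4. The scheme \eqref{scheme} is built in \S5 and summarized in \S6, and the main theorem is deduced in \S7. Two auxiliary lemmas are proved in the appendix.

\section{Main results}

\subsection{The Floquet operator}
We treat \eqref{floq} and its modulated version together. Fix $d\geq1$ and $\nu\geq0$, and put $D=d+\nu$. We identify $L^2(\T^D)$ with $\ell^2(\Z^D)$ by the Fourier transform and write $n=(n',n'')\in\Z^d\times\Z^\nu$. Let $|n|=\max_l|n_l|$, $\la n\ra=1+|n|$ and
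\begin{align*}
\|V\|_s=\sum_{n\in\Z^D}\la n\ra^s|\widehat V(n)|.
\end{align*}
Every $V\in C^{m}(\T^D)$ with $m>s+D$ has $\|V\|_s<\infty$. Put
\begin{align*}
Q_0(n)=n'\cdot n',\qquad Q_b(n)=n''_b\quad(1\leq b\leq\nu).
\end{align*}
Let $P$ be a real polynomial of degree at most two in $n'$. For $t=(t_0,\dots,t_\nu)\in\T^{1+\nu}$ define
\begin{align*}
\Phi_t(n)=\sum_{b=0}^\nu t_bQ_b(n)+P(n'),\qquad U_t=e^{-\ii\Phi_t}e^{-\ii V},
\end{align*}
where $\Phi_t$ acts as a Fourier multiplier. For $\nu=0$, $P=0$ and $t_0=T$ this is \eqref{floq}.

\subsection{The main theorem}
\begin{thm}\label{main}
There are $s_0\geq4(\nu+1)$ and $c,\varepsilon_0>0$, depending only on $d$ and $\nu$, with the following property. Let $V$ be real and $\|V\|_{s_0}\leq\varepsilon\leq\varepsilon_0$. Then for every $P$ there is a Borel set $\mathcal G\subset\T^{1+\nu}$ with $\mes(\T^{1+\nu}\setminus\mathcal G)\leq\varepsilon^c$ such that, for $t\in\mathcal G$:
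\begin{itemize}
\item[(i)] $U_t$ has pure point spectrum.
\item[(ii)] If $s\geq s_0$, $\|V\|_s<\infty$ and $0\leq p\leq s/4$, then there is $C>0$ such that
\begin{align*}
\|f(U_t)\|_{H^p\to H^p}\leq C\sup|f|
\end{align*}
for all bounded Borel functions $f$. In particular,
\begin{align*}
\sup_{j\in\Z}\|U_t^j\psi\|_{H^p}\leq C\|\psi\|_{H^p},
\end{align*}
and $U_t$ has an orthonormal basis of eigenfunctions in $H^p$.
\end{itemize}
\end{thm}

\begin{rem}
Smallness is required only in the norm $\|\cdot\|_{s_0}$, and $\mathcal G$ does not depend on $s$. So if $V$ is also $C^\infty$, all Sobolev norms are bounded in time, without loss of derivatives.
\end{rem}

\subsection{Application to kicked rotors}
\begin{ex}[The original rotor and interacting rotors]
Consider \eqref{rotor} with
\begin{align}\label{coupled}
V(x)=\kappa\sum_{l=1}^d\cos x_l+g\sum_{l<l'}\cos(x_l-x_{l'}).
\end{align}
For $d=1$ this is the model of \cite{CCIF79}. For $d\geq2$ it describes $d$ identical rotors which interact during the kicks.
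\end{ex}

\begin{cor}
Let $V$ be given by \eqref{coupled}, with $|\kappa|+|g|$ small in terms of $d$. For all $T\in[0,2\pi]$ outside a set of measure $O((|\kappa|+|g|)^c)$, the operator \eqref{floq} has an orthonormal basis of $C^\infty$ eigenfunctions. Moreover, for every $p\geq0$, each solution of \eqref{rotor} with $H^p$ initial data is bounded in $H^p$ for all time.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} with $\nu=0$ and $P=0$. Sobolev norms are constant between kicks.
\end{proof}

\begin{ex}[The modulated rotor, \cite{CGS89,Cha08}]
Let $\nu\geq1$ and $y,\omega\in\T^\nu$, and consider
\begin{align}\label{mod}
\psi_{j+1}=e^{\ii T\Delta}e^{-\ii V(\cdot,\,y+j\omega)}\psi_j,\qquad\psi_j\in L^2(\T^d).
\end{align}
The experiment of \cite{Cha08} corresponds to $V(x,y)=\kappa(1+g\cos y_1\cos y_2)\cos x$.
\end{ex}

\begin{cor}
Let $V$ and $s$ be as in Theorem \ref{main}, with $P=0$ and $(T,\omega)\in\mathcal G$. If $0\leq p\leq s/4-\nu$, the solutions of \eqref{mod} satisfy
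\begin{align*}
\sup_{y\in\T^\nu}\sup_{j\geq0}\|\psi_j\|_{H^p}\leq C\|\psi_0\|_{H^{p+\nu}}.
\end{align*}
\end{cor}
\begin{proof}
Let $t=(T,\omega)$ and $\Psi(x,y)=\psi_0(x)$. Then $\psi_j=(U_t^j\Psi)(\cdot,y+j\omega)$. Use (ii) in $H^{p+\nu}(\T^D)$, which embeds in $C(\T^\nu;H^p(\T^d))$.
\end{proof}

\section{Preliminaries}

\subsection{The notation}
\begin{itemize}
\item Unless other dependence is indicated, $C$ and the word ``large'' refer to constants depending only on $d$ and $\nu$.
\item A \textit{cube} is a set $\Lambda_R(x)=\{y\in\Z^D:|y-x|\leq R\}$ with an integer $R\geq0$. The restriction of a matrix $Y$ to $\Lambda\times\Lambda$ is $Y_\Lambda$.
\item For a matrix $Y$ on $\Z^D$, $|Y|$ has the entries $|Y(x,y)|$, and
\begin{align*}
\|Y\|_s=\sup_x\sum_y\la x-y\ra^s|Y(x,y)|.
\end{align*}
For the matrix $\widehat V(x-y)$ of multiplication by $V$, this is the norm of \S2.
\item Inequalities between matrices or sequences hold entry by entry.
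\item A sequence $u$ is \textit{tempered} if $\sup_n\la n\ra^{-D}|u(n)|<\infty$.
\end{itemize}

\subsection{Tame property and smoothing operator}
The next lemma is the version, for our norm, of the two basic inequalities of \cite{Shi23}. Let $S_RY$ be obtained from $Y$ by deleting the entries with $|x-y|>R$.

\begin{lem}\label{tame}
For $s\geq1$ and $R>0$,
\begin{align}
\|Y_1\cdots Y_j\|_s&\leq j^{s-1}\sum_{l=1}^j\|Y_l\|_s\prod_{l'\neq l}\|Y_{l'}\|_0,\label{tame1}\\
\|Y-S_RY\|_0&\leq R^{-s}\|Y\|_s.\label{smooth}
\end{align}
\end{lem}
The proof is in the appendix. We will sum Neumann series in the following form.

\begin{lem}\label{neumann}
Let $\mathcal R\subset\Z^D$, and let $E\geq0$ satisfy $\|E\|_0\leq1/2$ and $\|E\|_D<\infty$. Put $F=\sum_{j\geq0}E^j\mathbf 1_{\mathcal R}$. Then $F(x,y)=0$ for $y\notin\mathcal R$, and
\begin{align*}
\|F\|_0\leq2,\qquad\|F\|_s\leq C(s)(1+\|E\|_s)\quad(s\geq1).
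\end{align*}
If $u$ is tempered and $|u|\leq E|u|$ outside $\mathcal R$, then $|u|\leq F|u|$ on $\Z^D$.
\end{lem}
\begin{proof}
By \eqref{tame1}, $\|E^j\|_s\leq j^s2^{1-j}\|E\|_s$, which gives the bounds. Iterating $|u|\leq\mathbf 1_{\mathcal R}|u|+E|u|$ gives $|u|\leq F|u|+E^j|u|$ for each $j$. Finally, $(E^j|u|)(x)\leq C(u)\la x\ra^D\|E^j\|_D\to0$.
\end{proof}

\subsection{The Cayley transform}
Following \cite{FGP82}, let $W=\tan(V/2)$, so that $e^{-\ii V}=(I-\ii W)(I+\ii W)^{-1}$. The norm $\|\cdot\|_{s_0}$ is submultiplicative and the Taylor coefficients of $\tan$ are nonnegative. Hence $\|W\|_{s_0}\leq\tan(\varepsilon/2)\leq\varepsilon$ for $\varepsilon\leq1$. By \eqref{tame1}, $\|W\|_s<\infty$ whenever $\|V\|_s<\infty$.

For $\varphi:\Z^D\to\R$ and a cube $\Lambda$, define
\begin{align*}
A(\varphi)=e^{\ii\varphi}(I+\ii W)-(I-\ii W),\qquad U_\Lambda(\varphi)=e^{-\ii\varphi}(I-\ii W_\Lambda)(I+\ii W_\Lambda)^{-1}.
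\end{align*}
Since $W_\Lambda$ is Hermitian, $U_\Lambda(\varphi)$ is unitary. We have
\begin{align}\label{fact}
A_\Lambda(\varphi)=e^{\ii\varphi}(I-U_\Lambda(\varphi))(I+\ii W_\Lambda),\qquad|A(x,y)|\leq2|\widehat W(x-y)|\quad(x\neq y).
\end{align}

\begin{defn}
Let $0<\delta<1$. A cube $\Lambda$ is \textit{$\delta$-resonant} for $\varphi$ if $\det A_\Lambda(\varphi+\sigma)=0$ for some $\sigma\in(-\delta,\delta)$. Equivalently, $U_\Lambda(\varphi)$ has an eigenvalue $e^{\ii\sigma}$ with $|\sigma|<\delta$.
\end{defn}
By \eqref{fact}, a cube which is not $\delta$-resonant satisfies
\begin{align}\label{nr}
\|A_\Lambda(\varphi)^{-1}\|_{\ell^2\to\ell^2}\leq2/\delta.
\end{align}

\subsection{Semi-algebraic sets}
A subset of $\R^m$ has \textit{complexity} at most $B$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. We regard $\T^m$ as a subset of $\R^{2m}$ through the cosines and sines of the angles. We use quantifier elimination in the following quantitative form.

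\begin{lem}[\cite{Ren92}, {\cite[Chapter 14]{BPR06}}]\label{qe}
A set defined by a first order formula in at most $m$ real variables, free or bound, which involves at most $B\geq2$ real polynomials of degree at most $B$, has complexity at most $B^{C(m)}$.
\end{lem}

We also use two standard facts. A semi-algebraic set has the same measure as its closure, and a semi-algebraic function of one variable is $C^1$ outside a finite set. The following consequence is proved in the appendix.

\begin{lem}\label{curve}
Let $Y\subset\T^m$ have complexity at most $B\geq2$. Up to finitely many points, the projection of $Y$ to the first angle is a union of at most $B^{C(m)}$ open arcs. Over each arc there is a $C^1$ section with values in $Y$, along which every angle is monotone and varies by at most $\pi/2$.
\end{lem}

\section{Analysis of resonances}

Let $q$ be the homogeneous quadratic part of $P$. For $X=(t,\alpha,\theta)\in\T^{1+\nu}\times\T\times\T^d=\T^{D+2}$, put
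\begin{align*}
\varphi_X(n)=\sum_{b=0}^\nu t_bQ_b(n)+\alpha+\theta\cdot n'+q(n')\pmod{2\pi}.
\end{align*}
For fixed $t$, this family contains $\Phi_t-\mathcal E$ for every quasi-energy $\mathcal E$. It is also invariant under translations of $n$. The derivative of $\varphi_X$ in a direction $v=(v_t,v_\alpha,v_\theta)\in\R^{D+2}$ is
\begin{align*}
f_v(n)=\sum_{b=0}^\nu v_{t_b}Q_b(n)+v_\alpha+v_\theta\cdot n'.
\end{align*}
Let $e$ be the unit vector in the direction of $\alpha$, so that $\varphi_{X+\sigma e}=\varphi_X+\sigma$.

\subsection{The normal to a resonance}
\begin{lem}\label{normal}
Let $R$ be a large integer and $\Lambda\subset\Lambda_{3R}(0)$ a cube. There is a polynomial $p_\Lambda$ in $e^{\ii X_1},\dots,e^{\ii X_{D+2}}$, of degree at most $R^{D+3}$, with the same zeros as $X\mapsto\det A_\Lambda(\varphi_X)$ and with the following properties.
\begin{itemize}
\item[(i)] For $X$ outside a closed nowhere dense subset of $\T^{D+2}$, every zero of $p_\Lambda$ of the form $X+\sigma e$ is \emph{simple}, in the sense that $\partial_\alpha p_\Lambda\neq0$ there.
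\item[(ii)] At a simple real zero, the vector $g_\Lambda=\nabla_Xp_\Lambda/\partial_\alpha p_\Lambda$ is real, and
\begin{align}\label{cone}
\min_\Lambda f_v\leq g_\Lambda\cdot v\leq\max_\Lambda f_v\quad\text{for all }v\in\R^{D+2}.
\end{align}
\end{itemize}
\end{lem}
\begin{proof}
Each $e^{\ii\varphi_X(n)}$ is a constant times a Laurent monomial. Multiply every row of $A_\Lambda$ by $\prod_{b\geq1}e^{3\ii Rt_b}\prod_le^{3\ii R\theta_l}$. The determinant becomes a polynomial of degree at most $(7R)^D\cdot16DR^2\leq R^{D+3}$. Since $\det(I+\ii W_\Lambda)\neq0$, its leading coefficient in $e^{\ii\alpha}$ is a nonzero multiple of a monomial. Thus its irreducible factors which do not involve $e^{\ii\alpha}$ are single variables, and these never vanish. Let $p_\Lambda$ be the product of the remaining distinct irreducible factors. The zeros are unchanged, for complex $X$ as well. The resultant of $p_\Lambda$ and its derivative with respect to $e^{\ii\alpha}$ is a nonzero polynomial in the other variables. This gives (i).

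Let $X$ be a simple real zero. By the implicit function theorem there is a holomorphic function $\sigma(X')$ near $X$ with $\sigma(X)=0$, $p_\Lambda(X'+\sigma(X')e)=0$ and $\nabla\sigma(X)=-g_\Lambda$. For real $X'$, the number $e^{\ii\sigma(X')}$ is an eigenvalue of the unitary matrix $U_\Lambda(\varphi_{X'})$. So $\sigma(X')$ and $g_\Lambda$ are real.

Now let $U^{(h)}=U_\Lambda(\varphi_{X+hv}+\sigma(X+hv))$ for small real $h$, and choose unit vectors with $U^{(h)}\psi_h=\psi_h$. Along some sequence $h\to0$ we have $\psi_h\to\psi$, where $U^{(0)}\psi=\psi=(U^{(0)})^*\psi$. Hence $\la\psi,(U^{(h)}-U^{(0)})\psi_h\ra=0$. Dividing by $h$ and passing to the limit gives $\la\psi,(f_v-g_\Lambda\cdot v)\psi\ra=0$, which implies \eqref{cone}.
\end{proof}

\subsection{A Sard type estimate}
Put $K=D+3$. For $0\leq b\leq\nu$, let $\mathcal V_b$ be the space of all $v\in\R^{D+2}$ with $v_{t_{b'}}=0$ for $b'\neq b$.

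Fix cubes $\Lambda_1,\dots,\Lambda_r$, an index $b$, and $\eta,\gamma,\delta\in(0,1)$. We call $(X,\sigma_1,\dots,\sigma_r)$ \textit{rigid} if the following two conditions hold.
\begin{itemize}
\item For $1\leq l\leq r$, we have $|\sigma_l|<\delta$ and $X+\sigma_le$ is a simple zero of $p_{\Lambda_l}$.
\item With $g_l=g_{\Lambda_l}(X+\sigma_le)$, there is no Euclidean unit vector $v\in\mathcal V_b$ such that
\begin{align}\label{flex}
|v_{t_b}|\geq\eta,\qquad|g_l\cdot v|\leq\gamma\quad(1\leq l\leq r).
\end{align}
\end{itemize}
Thus at a rigid point one cannot move $t_b$ and keep all the resonances, unless the phases move very fast.

\begin{lem}\label{sard}
There is an integer $C_1\geq1$, depending only on $d$ and $\nu$, with the following property. If $R$ is large, $1\leq r\leq K$ and $\Lambda_1,\dots,\Lambda_r\subset\Lambda_{3R}(0)$, then the closure of the $t$-projection of the set of rigid points has measure at most $R^{C_1}(\eta+\delta/\gamma)$.
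\end{lem}
\begin{proof}
Write $|\sigma_l|<\delta$ as $\cos\sigma_l>\cos\delta$, and $|g_l\cdot v|\leq\gamma$ as $|\nabla p_{\Lambda_l}\cdot v|^2\leq\gamma^2|\partial_\alpha p_{\Lambda_l}|^2$. Rigidity is then a first order formula with boundedly many variables and polynomials, all of degree at most $CR^{D+3}$. The numbers $\eta,\gamma,\delta$ enter only as coefficients. By Lemma \ref{qe}, the rigid set has complexity at most $R^C$. The same is true of its slices obtained by fixing all $t_{b'}$ with $b'\neq b$.

Apply Lemma \ref{curve} to such a slice, with $t_b$ as the first angle. We get at most $R^C$ arcs $J$, and over each of them a $C^1$ curve $(X,\sigma_1,\dots,\sigma_r)$ of rigid points parametrized by $t_b$. Let $w\geq1$ be the Euclidean length of $\dot X$, and let $v=\dot X/w\in\mathcal V_b$. Then $v_{t_b}=1/w$. Differentiating $p_{\Lambda_l}(X+\sigma_le)=0$ gives $g_l\cdot v=-\dot\sigma_l/w$. Since \eqref{flex} fails, either $\eta w>1$ or $|\dot\sigma_l|>\gamma$ for some $l$. So on $J$,
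\begin{align*}
1\leq\eta w+\gamma^{-1}\sum_{l=1}^r|\dot\sigma_l|.
\end{align*}
By monotonicity, $\int_Jw\leq(D+2)\pi/2$ and $\int_J|\dot\sigma_l|\leq2\delta$. Hence $\mes J\leq C(\eta+\delta/\gamma)$. Sum over the arcs and integrate over the other $t_{b'}$. The projection is semi-algebraic, so taking its closure does not change its measure.
\end{proof}

\subsection{Annuli without resonances}
We now fix the exponents:
\begin{equation}\label{const}
\begin{gathered}
C_2=C_1+K(D+1)+2,\qquad a=2C_2+2,\qquad\chi=a^K,\\
\tau=\chi(C_2+20K),\qquad s_0=\chi(\tau+D).
\end{gathered}
\end{equation}

\begin{defn}
A site $x$ is \textit{$L$-resonant} for $\varphi$ if some cube $\Lambda_R(x)$ with $0\leq R\leq L$ is $L^{-\tau}$-resonant for $\varphi$.
\end{defn}

\begin{prop}\label{annulus}
Let $L$ be a large integer and $R_l=L^{a^l}$ for $1\leq l\leq K$. There is a closed set $\mathcal B(L)\subset\T^{1+\nu}$ with $\mes\mathcal B(L)\leq1/L$ and the following property. For all $t\notin\mathcal B(L)$, all $\alpha,\theta$ and all $x\in\Z^D$, at least one of the annuli
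\begin{align*}
\{y:R_l/2<|y-x|\leq2R_l\},\qquad1\leq l\leq K,
\end{align*}
contains no $L$-resonant site for $\varphi_{(t,\alpha,\theta)}$.
\end{prop}
\begin{proof}
By translation invariance of $W$ and of the family $\varphi_X$, we may take $x=0$. An \textit{$l$-cube} is a cube of radius at most $L$ centered in the $l$-th annulus. There are at most $R_l^{D+1}$ of them, and they lie in $\Lambda_{3R_l}(0)$. Put
\begin{align*}
\delta=L^{-\tau},\qquad\gamma=R_K^{-3K-1},\qquad\eta_0=1,\qquad\eta_r=R_r^{-C_2}\quad(1\leq r<K).
\end{align*}
Since $R_K=L^\chi$, \eqref{const} gives $\delta/\gamma\leq R_K^{-C_2}\leq\eta_r$.

Let $\mathcal B(L)$ be the union of the closed sets in Lemma \ref{sard}, taken with $R=R_r$ and $\eta=\eta_r$. The union is over $1\leq r<K$, over $0\leq b\leq\nu$, and over all choices of $l$-cubes $\Lambda_l$, $1\leq l\leq r$. Then
\begin{align*}
\mes\mathcal B(L)\leq\sum_{r=1}^{K-1}(\nu+1)R_r^{K(D+1)+C_1}\cdot2\eta_r\leq CR_1^{-2}\leq1/L.
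\end{align*}

Suppose that the assertion fails at $X=(t,\alpha,\theta)$ with $t\notin\mathcal B(L)$. Then for each $l\leq K$ there is a $\delta$-resonant $l$-cube $\Lambda_l$. These conditions, and the condition $t\notin\mathcal B(L)$, are open in $X$. By Lemma \ref{normal}(i) we may therefore perturb $X$ and assume that there are simple zeros $X+\sigma_le$ of $p_{\Lambda_l}$ with $|\sigma_l|<\delta$. Let $g_1,\dots,g_K\in\R^{D+2}$ be the corresponding normals. We will show that they are linearly independent, which is impossible because $K=D+3$.

\textbf{Choice of test vectors.} Let $1\leq j\leq K$, and write $R=R_j$ and $\eta=\eta_{j-1}$. By the choice of $a$, we have $\eta\sqrt R\geq L$. For each $b$ there is a unit vector $v\in\mathcal V_b$ with
\begin{align}\label{test}
|v_{t_b}|\geq\eta,\qquad|g_l\cdot v|\leq\gamma\quad(l<j).
\end{align}
For $j=1$, take the coordinate vector of $t_b$. For $j>1$, such a vector exists because $(X,\sigma_1,\dots,\sigma_{j-1})$ is not rigid. We choose $b$ according to the center $y$ of $\Lambda_j$. Note that $L\leq R^{1/4}$.
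\begin{itemize}
\item[\textbf{Case 1.}] $|y'|\geq\sqrt R$. Take $b=0$. On $\Lambda_j$ we have $|n'|\geq\sqrt R/2$, and so
\begin{align*}
|v_{t_0}Q_0(n)|-|v_\alpha+v_\theta\cdot n'|\geq\eta|n'|^2-1-\sqrt d\,|n'|\geq1.
\end{align*}
\item[\textbf{Case 2.}] $|y'|<\sqrt R$. Take $b\geq1$ with $|y''_b|>R/2$. On $\Lambda_j$, the coordinate $n''_b$ has a constant sign, $|n''_b|\geq R/4$ and $|n'|\leq2\sqrt R$. So
\begin{align*}
|v_{t_b}Q_b(n)|-|v_\alpha+v_\theta\cdot n'|\geq\eta R/4-1-2\sqrt{dR}\geq1.
\end{align*}
\end{itemize}
In both cases $f_v$ has a constant sign on $\Lambda_j$, and $|f_v|\geq1$ there. Denote this vector by $v_j$. By \eqref{cone}, $|g_j\cdot v_j|\geq1$.

\textbf{Independence of the normals.} Consider the $K\times K$ matrix $(g_l\cdot v_j)_{l,j}$. Its diagonal entries have modulus at least $1$. By \eqref{test}, the entries above the diagonal have modulus at most $\gamma$. By \eqref{cone}, all entries have modulus at most $R_K^3$. Every permutation other than the identity uses an entry above the diagonal. Hence the determinant has modulus at least
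\begin{align*}
1-K!\,\gamma R_K^{3K}=1-K!/R_K>0.
\end{align*}
This is the desired contradiction.
\end{proof}

\subsection{Separation of low and high modes}
Let $L_0$ be a large integer and $L_{k+1}=L_k^\chi$. For $M\in\{2^jL_0^4:j\geq0\}$, define $k=k(M)$ by $L_k^4\leq M<L_{k+1}^4$, and put
\begin{align*}
\mathcal I_M=\{x:|x|\leq M/(4D)\},\qquad\mathcal O_M=\{x:3M/4\leq|x|\leq3M\}.
\end{align*}

\begin{prop}\label{wegner}
There is an open set $\mathcal B'\subset\T^{1+\nu}$ with $\mes\mathcal B'\leq1/L_0$ and the following property. For $t\notin\mathcal B'$, every $\mathcal E\in\R$ and every $M$, at least one of $\mathcal I_M$ and $\mathcal O_M$ contains no $L_{k(M)}$-resonant site for $\Phi_t-\mathcal E$.
\end{prop}
\begin{proof}
Let $k=k(M)$ and $\delta=L_k^{-\tau}$. Then $\delta\leq M^{-\tau/(4\chi)}\leq M^{-4D-1}$. Take cubes $\Lambda$ and $\widetilde\Lambda$ of radius at most $L_k\leq M^{1/4}$, centered in $\mathcal I_M$ and $\mathcal O_M$ respectively. On $\Lambda$ we have $|n|\leq M/(2D)$. On $\widetilde\Lambda$, some coordinate has a constant sign and modulus at least $2M/3$. Let $b=0$ if this coordinate belongs to $n'$. Otherwise let $b$ be its index in $n''$. For $n\in\Lambda$ and $\tilde n\in\widetilde\Lambda$, the difference $Q_b(\tilde n)-Q_b(n)$ has a constant sign. Its modulus lies in $[H,CH]$, where $H=M^2/6$ if $b=0$ and $H=M/6$ otherwise.

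Fix all parameters but $t_b$. By the perturbation theory of analytic families of normal matrices \cite[Chapter II]{Kat95}, the eigenvalues of $U_\Lambda(\Phi_t)$ can be written as $e^{-\ii\lambda(t_b)}$ with $\lambda$ real analytic. Moreover $\dot\lambda=\la\psi,Q_b\psi\ra$ for a unit eigenvector $\psi$. The same holds for $\widetilde\Lambda$. So each difference $\tilde\lambda-\lambda$ is monotone, with speed in $[H,CH]$. It is therefore within $2\delta$ of $2\pi\Z$ only on a set of $t_b\in[0,2\pi]$ of measure at most $C\delta$.

If both cubes are $\delta$-resonant for $\Phi_t-\mathcal E$, then some difference is within $2\delta$ of $2\pi\Z$. There are at most $CM^{4D}$ choices of the two cubes and the two eigenvalues. So the open set of $t$ for which the assertion fails at $M$ has measure at most $C/M$. The sum over $M$ is at most $CL_0^{-4}\leq1/L_0$.
\end{proof}

\section{The Nash-Moser scheme}

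In this section we fix $\varphi=\varphi_{(t,\alpha,\theta)}$ and write $A=A(\varphi)$. Let $\mathcal R_k$ be the set of $L_k$-resonant sites for $\varphi$. We look for matrices $F_k\geq0$ such that
\begin{equation}\label{Hk}\tag{$\mathrm H_k$}
\begin{cases}
F_k(x,y)=0\ \text{for }y\notin\mathcal R_k,\\
|u|\leq F_k|u|\ \text{for every tempered solution of }Au=0,\\
\|F_k\|_0\leq2,\quad\|F_k\|_{s_0}\leq L_k^{2s_0}.
\end{cases}
\end{equation}

\subsection{The iteration step}
\begin{prop}\label{step}
Let $L_0$ be large, $\|W\|_{s_0}\leq1$ and $t\notin\mathcal B(L_k)$. If $F_k$ satisfies $(\mathrm H_k)$, then there is $F_{k+1}$ satisfying $(\mathrm H_{k+1})$. Moreover, for all $s\geq s_0$,
\begin{align}\label{high}
\|F_{k+1}\|_s\leq C(s)(1+\|W\|_s)L_{k+1}^{\tau+D}\left(L_{k+1}^s+\|F_k\|_s\right).
\end{align}
\end{prop}
\begin{proof}
Let $x\notin\mathcal R_{k+1}$. Proposition \ref{annulus} with $L=L_k$ gives an integer $R=R(x)\in[L_k^a,L_{k+1}]$ such that
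\begin{align}\label{free}
w\in\mathcal R_k\ \Longrightarrow\ |w-x|\leq R/2\ \text{ or }\ |w-x|>2R.
\end{align}
The cube $\Lambda=\Lambda_R(x)$ is not $L_{k+1}^{-\tau}$-resonant. Put $G(x,z)=|A_\Lambda^{-1}(x,z)|$ for $z\in\Lambda$, and
\begin{align}\label{Edef}
E(x,w)=2\sum_{z\in\Lambda}\sum_{y\notin\Lambda}G(x,z)\,|\widehat W(z-y)|\,F_k(y,w).
\end{align}
All other entries of $G$ and $E$ are set to zero. By \eqref{nr} and the Cauchy-Schwarz inequality,
\begin{align}\label{Gb}
\|G\|_0\leq2(2L_{k+1}+1)^{D/2}L_{k+1}^\tau\leq L_{k+1}^{\tau+D},\qquad\|G\|_s\leq(2L_{k+1})^s\|G\|_0.
\end{align}
If $u$ is tempered and $Au=0$, then
\begin{align*}
u(x)=-\sum_{z\in\Lambda}\sum_{y\notin\Lambda}A_\Lambda^{-1}(x,z)A(z,y)u(y).
\end{align*}
By \eqref{fact} and $(\mathrm H_k)$, it follows that $|u|\leq E|u|$ outside $\mathcal R_{k+1}$.

\textbf{Estimate of the low norm.} In a nonzero term of \eqref{Edef} we have $w\in\mathcal R_k$, so \eqref{free} applies. If $|w-x|\leq R/2$, then $|y-w|>R/2$. If $|w-x|>2R$, then $|z-w|>R$. In both cases, one of $|z-y|$ and $|y-w|$ exceeds $R/2\geq R_*:=L_k^a/2$. Hence
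\begin{align*}
E\leq2G\,|W-S_{R_*}W|\,F_k+2G\,|W|\,(F_k-S_{R_*}F_k).
\end{align*}
By \eqref{Gb} and \eqref{const}, $\|G\|_0\leq L_k^{s_0}$. The smoothing inequality \eqref{smooth} and $a\geq4$ now give
\begin{align*}
\|E\|_0\leq2L_k^{s_0}R_*^{-s_0}\left(2+L_k^{2s_0}\right)\leq6\,(2/L_k)^{s_0}\leq1/2.
\end{align*}

\textbf{Estimate of the high norms.} We have $E\leq2G|W|F_k$. By the tame inequality \eqref{tame1} and \eqref{Gb}, $\|E\|_s$ is bounded by the right side of \eqref{high}.

Let $F_{k+1}$ be given by Lemma \ref{neumann} with $\mathcal R=\mathcal R_{k+1}$. Then \eqref{high} holds, after enlarging $C(s)$. So does $(\mathrm H_{k+1})$, except possibly for its last bound. For that bound, use $L_k^2\leq L_{k+1}$ and $s_0\geq\tau+D+1$ in \eqref{high}:
\begin{align*}
\|F_{k+1}\|_{s_0}\leq CL_{k+1}^{s_0+\tau+D}\leq L_{k+1}^{2s_0}.
\end{align*}
\end{proof}

\subsection{The initial step}
This is the only place where the smallness of the kick is essential.

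\begin{prop}\label{initial}
Let $L_0$ be large and $\|W\|_{s_0}\leq L_0^{-\tau-1}$. Then there is $F_0$ satisfying $(\mathrm H_0)$, with $\|F_0\|_s\leq C(s)(1+L_0^\tau\|W\|_s)$ for $s\geq s_0$.
\end{prop}
\begin{proof}
If $x\notin\mathcal R_0$, then \eqref{nr} for the cube $\{x\}$ gives $|A(x,x)|^{-1}\leq2L_0^\tau$. So every tempered solution of $Au=0$ satisfies $|u|\leq E|u|$ outside $\mathcal R_0$, where $E=4L_0^\tau|W|$. Since $\|E\|_0\leq\|E\|_{s_0}\leq4/L_0\leq1/2$, Lemma \ref{neumann} applies.
\end{proof}

\section{The iteration theorem}

We now choose the initial scale and the set of parameters:
\begin{align}\label{choice}
L_0=\lfloor\varepsilon^{-1/(\tau+1)}\rfloor,\qquad\mathcal G=\T^{1+\nu}\setminus\Big(\mathcal B'\cup\bigcup_{k\geq0}\mathcal B(L_k)\Big).
\end{align}
If $\varepsilon_0$ is small, then $L_0$ is large. The complement of $\mathcal G$ then has measure at most $3/L_0\leq\varepsilon^c$, where $c=1/(2\tau+2)$.

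\begin{thm}\label{iter}
Let $\|V\|_{s_0}\leq\varepsilon\leq\varepsilon_0$ and $t\in\mathcal G$. For all $\alpha$ and $\theta$ there are matrices $F_k$, $k\geq0$, satisfying $(\mathrm H_k)$ for $\varphi_{(t,\alpha,\theta)}$. If $s\geq s_0$ and $\|V\|_s<\infty$, then
\begin{align*}
\|F_k\|_s\leq C_sL_k^{2s},
\end{align*}
where $C_s$ does not depend on $k,t,\alpha,\theta$.
\end{thm}
\begin{proof}
The matrices are provided by Propositions \ref{initial} and \ref{step}. Put $c_k=\max\{1,L_k^{-2s}\|F_k\|_s\}$. Since $L_k^2\leq L_{k+1}$ and $s\geq\tau+D+1$, \eqref{high} gives
\begin{align*}
c_{k+1}\leq c_k\max\{1,\,2C(s)(1+\|W\|_s)/L_{k+1}\}.
\end{align*}
The last factor equals $1$ for large $k$, and $c_0$ is bounded by Proposition \ref{initial}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}
Let $\mathcal G$ be given by \eqref{choice}. Fix $t\in\mathcal G$ and $s\geq s_0$ with $\|V\|_s<\infty$. Write $U=U_t$ and $\Gamma=(I+\ii W)^{-1}$. In this proof, constants may depend on $V$, $\varepsilon$, $s$ and $p$.

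\textbf{Generalized eigenfunctions.} Define measures on the unit circle by
\begin{align*}
\mu_{m,n}(S)=\la\delta_m,\Gamma\mathbf 1_S(U)\Gamma^*\delta_n\ra,\qquad\mu=\sum_n\la n\ra^{-2D}\mu_{n,n}.
\end{align*}
The measure $\mu$ is finite. Since $\Gamma$ is invertible, $\mu(S)=0$ implies $\mathbf 1_S(U)=0$. The Cauchy-Schwarz inequality gives $|\mu_{m,n}(S)|\leq\la m\ra^D\la n\ra^D\mu(S)$. So the densities $\rho_z(m,n)=d\mu_{m,n}/d\mu$ satisfy, for $\mu$-almost every $z$,
\begin{equation}\label{rho}
\begin{gathered}
|\rho_z(m,n)|\leq\la m\ra^D\la n\ra^D,\qquad\rho_z(n,m)=\overline{\rho_z(m,n)},\\
\sum_n\la n\ra^{-2D}\rho_z(n,n)=1.
\end{gathered}
\end{equation}
For every bounded Borel function $f$,
\begin{align*}
e^{\ii\Phi_t}(I+\ii W)\,\Gamma Uf(U)\Gamma^*=e^{-\ii V}f(U)\Gamma^*=(I-\ii W)\,\Gamma f(U)\Gamma^*.
\end{align*}
Take matrix elements and apply Fubini's theorem, which is justified by \eqref{rho} and $\|W\|_D<\infty$. We find that for $\mu$-almost every $z=e^{-\ii\mathcal E}$, every column $u=\rho_z(\cdot,n)$ is a tempered solution of $A(\Phi_t-\mathcal E)u=0$.

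\textbf{Decay.} Fix such a $z$, and let $F_k$ be given by Theorem \ref{iter} for $\varphi=\Phi_t-\mathcal E$. Let $M$ and $k=k(M)$ be as in Proposition \ref{wegner}, and let
\begin{align*}
M\leq|m|<2M,\qquad|n|\leq M/(8D).
\end{align*}
By that proposition, $\mathcal R_k$ misses $\mathcal O_M$ or $\mathcal I_M$. So one of the points $m,n$ is at distance at least $M/(8D)$ from $\mathcal R_k$. Call it $x$, and call the other point $\tilde x$. Apply $(\mathrm H_k)$ to the column $\rho_z(\cdot,\tilde x)$ and use \eqref{rho}:
\begin{align*}
|\rho_z(m,n)|=|\rho_z(x,\tilde x)|&\leq\la x\ra^D\la\tilde x\ra^D\sum_{|y-x|\geq M/(8D)}F_k(x,y)\la x-y\ra^D\\
&\leq CM^{3D-s}\|F_k\|_s\leq CM^{3D-s/2}.
\end{align*}
In the last step we used $L_k^{2s}\leq M^{s/2}$. The sites with $|m|<L_0^4$ are covered by \eqref{rho}. Hence, uniformly in $z$,
\begin{align}\label{decay}
|\rho_z(m,n)|\leq C\la m\ra^{3D-s/2}\quad\text{whenever }|m|\geq16D|n|.
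\end{align}

\textbf{Pure point spectrum.} By \eqref{rho}, some column $u$ of $\rho_z$ is nonzero. By \eqref{decay}, $u\in\ell^2$. The equation $A(\Phi_t-\mathcal E)u=0$ says that $\psi=(I+\ii W)u$ satisfies $U\psi=z\psi$. Thus $\mu$ is carried by the countable set of eigenvalues of $U$. This proves (i).

\textbf{Sobolev norms.} The case $p=0$ is trivial, so let $0<p\leq s/4$. Let $\sup|f|\leq1$ and $\Xi=\Gamma f(U)\Gamma^*$. Then $\|\Xi\|_{\ell^2\to\ell^2}\leq1$. The entries $\Xi(m,n)=\int f(z)\rho_z(m,n)\,d\mu(z)$ also obey \eqref{decay}.

Let $\Pi_j$ be the projection onto $\{n:2^j\leq\la n\ra<2^{j+1}\}$, and fix $j_0$ with $2^{j_0}\geq64D$. If $l\leq j-j_0$, the Hilbert-Schmidt norm of $\Pi_j\Xi\Pi_l$ is at most $C2^{j(4D-s/2)}$. Since $s_0\geq16D+4$, we obtain
\begin{align*}
2^{p(j-l)}\|\Pi_j\Xi\Pi_l\|_{\ell^2\to\ell^2}\leq
\begin{cases}
C2^{-j},&0\leq l\leq j-j_0,\\
C2^{-p|j-l|},&l>j-j_0.
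\end{cases}
\end{align*}
By Schur's test, $\|\Xi\|_{H^p\to H^p}\leq C$. Now $f(U)=(I+\ii W)\Xi(I-\ii W)$, and $I\pm\ii W$ is bounded on $H^p$ because $\|W\|_p<\infty$. This proves the estimate in (ii).

The choice $f(z)=z^j$ gives the bound on $U^j\psi$. If $f$ is the indicator of an eigenvalue, the vectors $f(U)\delta_n$ lie in $H^p$ and span a dense subspace of the eigenspace. The Gram-Schmidt process gives the required basis, and this basis does not depend on $p$.
\end{proof}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{tame}]
By the triangle inequality and convexity,
\begin{align*}
\la x_0-x_j\ra^s\leq j^{s-1}\sum_{l=1}^j\la x_{l-1}-x_l\ra^s.
\end{align*}
Multiply by $\prod_l|Y_l(x_{l-1},x_l)|$ and sum over $x_j,x_{j-1},\dots,x_1$ in this order. This gives \eqref{tame1}. For \eqref{smooth}, note that $1\leq R^{-s}\la x-y\ra^s$ when $|x-y|>R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{curve}]
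Split the first circle into two open half circles and two points, and use the cosine as the coordinate on each half circle.

A nonempty bounded semi-algebraic set $S\subset\R$ is a finite union of points and intervals. Let $\xi=\inf S$, and let $\xi'$ be the largest number $\geq\xi$ such that the open interval $(\xi,\xi')$ is contained in $S$. Then $(\xi+\xi')/2\in S$. This selection rule is a first order formula of fixed length. Apply it to the first coordinate of the fiber of $Y$, then to the second coordinate of the remaining fiber, and so on. By Lemma \ref{qe}, we get a section of $Y$ whose graph has complexity at most $B^{C(m)}$.

For each coordinate of this section, consider the set where it is locally $C^1$. Consider also the subsets on which the coordinate and its derivative have prescribed signs, zero included. These sets are defined from the graph by formulas of fixed length. By Lemma \ref{qe}, each consists of at most $B^{C(m)}$ points and intervals. The first set omits only finitely many points of the projection. Cut the projection at all the endpoints. On each remaining arc, the cosine and sine of every angle are $C^1$, monotone and of constant sign. So every angle is $C^1$ and monotone, and it stays in one quadrant.
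\end{proof}

\end{document}
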